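\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}
\newtheorem*{convention}{Convention}
\newcommand{\p}{\partial}
\newcommand{\bp}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\X}{\mathcal X}
\newcommand{\ep}{\varepsilon}
\newcommand{\lc}{\lrcorner\,}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}
\title[Extension in unpolarized K\"ahler families]{On extension of adjoint forms in unpolarized K\"ahler families: $L^2$ estimates and twisted plurigenera}
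\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from the $d$-closed extension of differential forms by the exponential operator $e^{\iota_\varphi}$, due to Wei--Zhu and Rao--Zhang, we prove the Ohsawa--Takegoshi extension theorem for every holomorphic family of compact complex manifolds with a K\"ahler central fiber. The total space need not be K\"ahler. Its missing K\"ahler metric is replaced by a complex-valued $(1,1)$-form which extends the K\"ahler form holomorphically in the parameter.

As an application, the twisted plurigenera $h^0(X_t,mK_{X_t}+L)$, with $L$ semipositive, are locally constant in such a family if $m=1$ or if $mK_{X_0}+L$ is nef. We also obtain the deformation invariance of all the numbers $h^q(X_t,K_{X_t}\otimes E)$ with $E$ Nakano semipositive.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

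Let $\pi:\X\to\Delta$ be a holomorphic family of compact complex manifolds over a disk. If the central fiber $X_0$ is K\"ahler, then so are the nearby fibers, by Kodaira--Spencer \cite{KS60}. In general no neighborhood of $X_0$ in $\X$ is K\"ahler, because no K\"ahler class needs to remain of type $(1,1)$. This already happens for the twistor family of a K3 surface. We call such a family \emph{unpolarized}.

The distinction matters for the extension of sections. Y.-T. Siu \cite{Si02} proved that $h^0(X_t,mK_{X_t}+L)$ is constant in a projective family when $L$ has a smooth semipositive metric, and he conjectured the invariance of plurigenera for all families of K\"ahler manifolds. His main tool is the Ohsawa--Takegoshi theorem \cite{OT87}. Its versions for proper families, such as those of J. Cao \cite{Ca17} and X. Zhou--L. Zhu \cite{ZZ18}, require a K\"ahler total space.

For K\"ahler total spaces the theory has recently been completed. The case of nef canonical bundles is due to Deng--Ning--Wang--Zhou \cite{DNWZ26} and Chen--Rao--Wang \cite{CRW26}, and was also announced by M. P\u aun. The general case is due to Li--P\u aun--Wang--Zhou \cite{LPWZ26}, and the logarithmic and semipositively twisted versions to Liu--Wan \cite{LW26}.

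Less is known for unpolarized families. M. Levine \cite{Le83} extended pluricanonical forms with a smooth divisor. Cao--P\u aun \cite{CP20} gave criteria for infinitesimal extension, for metrics defined by holomorphic sections. Hu--Liu \cite{HL26a} proved Siu's conjecture and its logarithmic version by methods of the minimal model program. These results do not cover an arbitrary semipositive metric, and they give no $L^2$ estimate. To our knowledge, the following has remained open.

\begin{problem}
Does the Ohsawa--Takegoshi theorem hold when only the fibers are K\"ahler? Do the invariance theorems for semipositive twists hold in this generality?
\end{problem}

Our main result answers the first question. Write $\X_r:=\pi^{-1}\{|t|<r\}$.

\begin{bigthm}[Main Result]\label{A}
Assume that $X_0$ is K\"ahler. For every sufficiently small $r>0$ there is a constant $C$ with the following property. Let $L$ be any holomorphic line bundle on $\X_{2r}$ with a singular metric $e^{-\phi}$ such that $\ddb\phi\ge0$. Then every $s\in H^0(X_0,K_{X_0}+L)$ with $\int_{X_0}|s|^2e^{-\phi}<\infty$ admits an $S\in H^0(\X_r,K_\X+L)$ with
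$$
S|_{X_0}=s\wedge dt,\qquad \int_{\X_r}|S|^2e^{-\phi}\le C\int_{X_0}|s|^2e^{-\phi}.
$$
\end{bigthm}

The hypothesis on $X_0$ cannot be dropped, and $C$ cannot be the optimal constant of the polarized case; see Remark \ref{sharp}. On the second question we prove three theorems.

\begin{bigthm}\label{B}
Assume that $X_0$ is K\"ahler, and let $L$ be a line bundle on $\X$ with a smooth semipositive metric. Suppose that $m=1$, or that $m\ge2$ and $mK_{X_0}+L$ is nef. Then every section of $mK_{X_0}+L$ extends to a neighborhood of $X_0$, and $h^0(X_t,mK_{X_t}+L)$ is constant for small $t$.
\end{bigthm}

For trivial $L$ this is contained in \cite{HL26a}, and for K\"ahler $\X$ in \cite{LW26}. Semipositivity of $L$ cannot be weakened to nefness, see \cite{HL26b}. We do not settle the case where $m\ge2$ and $mK_{X_0}+L$ is not nef (Remark \ref{notnef}). Theorem \ref{B} follows from Theorem \ref{A} and the next result.

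\begin{bigthm}\label{C}
Let $X_0$ and $L$ be as in Theorem \ref{B}, and let $m\ge1$. If $mK_{X_0}+L$ is nef, then on a neighborhood of $X_0$ the bundle $mK_\X+L$ has a singular metric of semipositive curvature whose restriction to $X_0$ has minimal singularities.
\end{bigthm}

The last theorem is due to J. Koll\'ar \cite{Ko86} and K. Takegoshi \cite{Ta95} in the projective untwisted case and in the case of a K\"ahler total space, respectively.

\begin{bigthm}\label{D}
Assume that all fibers are K\"ahler, and let $E$ be a Nakano semipositive Hermitian holomorphic vector bundle on $\X$. Then $h^q(X_t,K_{X_t}\otimes E)$ is independent of $t$ for every $q$.
\end{bigthm}

Let us describe the strategy. Rao--Zhang \cite{RZ22}, following Wei--Zhu, extend a closed form on $X_0$ to a closed form $e^{\iota_\varphi}\mu(t)$ which is holomorphic in $t$ and respects the Hodge filtration of $X_t$. To obtain K\"ahler metrics they correct its $(1,1)$-part and take the real part, which destroys the holomorphic dependence on $t$. We keep the complex-valued form. It gives a $(1,1)$-form $\Omega$ on $\X$ with positive real part and small imaginary part, such that
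$$
dt\wedge\bp\Omega=0 .
$$
We then carry out H\"ormander's method with $\Omega$ in place of a K\"ahler form. The torsion involves only the direction of the base, so a weight $C|t|^2$ absorbs it. Orthogonal projection is replaced by the Lax--Milgram lemma.

For Theorem \ref{C} we use fiberwise twisted K\"ahler--Einstein metrics, as in \cite{DNWZ26,LPWZ26}. In an unpolarized family we can control their variation at a fiber only if the twisting class is parallel there, and in general no class is parallel everywhere. We therefore take a penalized supremum over a cone of classes. At each maximum point, a closed extension of the maximizing form provides a barrier.

\begin{convention}
The fibers are connected of dimension $n$, and $K_\X$ is identified with $K_{\X/\Delta}$ by $dt$. Local coordinates on $\X$ are of the form $(z^1,\dots,z^n,t)$. For a section $S$ of $K_\X+L$, the expression $|S|^2e^{-\phi}$ is a volume form, and similarly on the fibers. The letter $C$ denotes positive constants which may change from line to line.
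\end{convention}

\section{Extension of closed forms: holomorphic and real versions}

Throughout this section $(X_0,\omega_0)$ is K\"ahler.

\subsection{Holomorphic extension}
After shrinking the disk, $\X$ is diffeomorphic to $X_0\times\Delta$ in such a way that its $(1,0)$-forms are spanned by $dt$ and $dz^j+\varphi(t)\lc dz^j$. Here the $z^j$ are holomorphic coordinates of $X_0$, and $\varphi(t)\in A^{0,1}(X_0,T^{1,0}_{X_0})$ is an integrable Beltrami differential, holomorphic in $t$, with $\varphi(0)=0$; see \cite[Chapter 9]{Vo02}. We use the following theorem of Wei--Zhu.

\begin{theorem}[{\cite[Section 3.3]{RZ22}}]\label{closed}
Let $X_0$ satisfy the $\p\bp$-lemma, and let $\mu_0\in A^{p,q}(X_0)$ be $d$-closed. For small $t$ there are forms $\mu(t)\in A^{p,q}(X_0)$, smooth in $(z,t)$ and holomorphic in $t$, with $\mu(0)=\mu_0$ and $d(e^{\iota_\varphi}\mu(t))=0$ on $X_0$.
\end{theorem}

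\begin{proposition}\label{Omega}
Near $X_0$ there are a smooth complex $(1,1)$-form $\Omega$ and a smooth $(0,2)$-form $\sigma$ on $\X$ such that $\bp\Omega=dt\wedge\sigma$, and $\Omega$ is real and positive at every point of $X_0$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{closed} to $\omega_0$, and regard
$$
\Psi:=e^{\iota_\varphi}\mu(t)=i\mu_{j\bar k}\,(dz^j+\varphi\lc dz^j)\wedge d\bar z^k
$$
as a $2$-form on $\X$. It has no $(0,2)$-part. As it is closed on the fibers and holomorphic in $t$, we have $d\Psi=dt\wedge\p_t\Psi$. The $(1,2)$-part of this equality is
$$
\bp\Psi^{1,1}=dt\wedge(\p_t\Psi)^{0,2}.
$$
Along $X_0$ the form $\Psi$ is the pull-back of $\omega_0$. So $\Omega:=\Psi^{1,1}+i\,dt\wedge d\bar t$ works.
\end{proof}

Write $\Omega=\omega+i\eta$ with $\omega,\eta$ real. For small $r$, the form $\omega$ is a Hermitian metric on $\X_{2r}$ and $|\eta|_\omega$ is as small as we wish. This $\omega$ is our reference metric on $\X$.

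\subsection{Real extension}
Fix a smooth family of K\"ahler metrics on the fibers over a neighborhood of a closed disk $\{|t|\le r_0\}$, equal to $\omega_0$ at $t=0$ \cite{KS60}. Harmonic forms refer to these metrics. The real harmonic $(1,1)$-forms on $X_t$ form a smooth vector bundle with fibers $H_t$.

\begin{lemma}\label{Gamma}
For $|t_0|\le r_0$ and $\beta\in H_{t_0}$, there is a real closed $2$-form $\Gamma$ near $\overline{\X_{r_0}}$ such that:
\begin{enumerate}
\item every $\Gamma|_{X_t}$ is harmonic, and $\Gamma|_{X_{t_0}}=\beta$;
\item the form $\Gamma^{0,2}$ on $\X$ vanishes at every point of $X_{t_0}$;
\item $\|\Gamma\|_{C^2}\le C\|\beta\|$, with $C$ independent of $t_0$ and $\beta$.
\end{enumerate}
Moreover, $\Upsilon_{j\bar k}:=\p_j\p_t\Gamma_{\bar t\bar k}|_{X_{t_0}}$ defines a tensor on $X_{t_0}$, independent of the coordinates $(z,t)$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the pull-back of $\beta$ under a smooth trivialization. On each fiber, $\Gamma_0$ differs from its harmonic part by the differential of a coexact $1$-form, which is smooth in $t$. Correcting $\Gamma_0$ by an exact form on $\X$, we get a closed form $\Gamma$ satisfying (1) and (3). Harmonic $(0,2)$-forms are antiholomorphic, so
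\begin{equation}\label{anti}
\p_j\Gamma_{\bar k\bar l}\equiv0 .
\end{equation}

Along $X_{t_0}$ we have $\Gamma^{0,2}=d\bar t\wedge\zeta$, with $\zeta\in A^{0,1}(X_{t_0})$. Since $\bp\Gamma^{0,2}=0$, the coefficients of $\bp\zeta$ are the $\p_{\bar t}\Gamma_{\bar k\bar l}$. By \eqref{anti}, the $(0,2)$-form $\bp\zeta$ is $d$-closed, so it vanishes by the $\p\bp$-lemma. Write $\zeta=\zeta_h+\bp w$ with $\zeta_h$ harmonic and $w$ of mean zero. Extend the closed form $\xi:=\zeta_h+dw$ to $\X$ by pull-back, and subtract $d\bar t\wedge\xi+dt\wedge\bar\xi$ from $\Gamma$. This gives (2) and keeps (1). It keeps (3) by elliptic estimates.

By (2), we have $\p\Gamma^{0,2}=dt\wedge P$ along $X_{t_0}$, where $P$ is an intrinsically defined section of $\Lambda^{0,2}T^*\X|_{X_{t_0}}$. Thus $\Upsilon_{j\bar k}=\p_jP_{\bar t\bar k}$. In other coordinates, $P_{\bar t\bar k}$ becomes a combination of the $P_{\bar t\bar l}$ and the $P_{\bar p\bar l}$ with antiholomorphic coefficients. As $\p_jP_{\bar p\bar l}=0$ by \eqref{anti}, the last assertion follows.
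\end{proof}

\section{$L^2$ extension}

Fix $r\le1/4$ so small that $|\eta|_\omega$ is less than a dimensional constant, specified below, on $\X_{2r}$. In this section $C$ depends only on the family and on $r$, while $C_L$ may also depend on $L,\phi,s$. Put $F:=K_\X+L$.

\subsection{The basic estimate}
Let $Y\subset\X_r$ be open, and let $\phi$ be smooth on $Y$. Let $\widehat\omega$ be a closed real $(1,1)$-form on $Y$ with $\omega_1:=\omega+\widehat\omega\ge\omega/2$. Then $\Omega_1:=\Omega+\widehat\omega$ still satisfies $\bp\Omega_1=dt\wedge\sigma$.

For an $F$-valued $(1,0)$-vector field $V=V^j\p_j$, where the indices now include $t$, set
$$
\dv V:=e^{\phi}\p_j(e^{-\phi}V^j),\qquad V^\flat:=-i\,V\lc\Omega_1,\qquad
\langle f,V\rangle:=\int_Y f_{\bar k}\overline{V^k}e^{-\phi}.
$$
Here $f$ is an $F$-valued $(0,1)$-form. The section $\dv V$ is globally defined: it is $D'V$, when $V$ is viewed as an $L$-valued $(n,0)$-form. For compactly supported $u$ we have $\langle\bp u,V\rangle=-\int u\,\overline{\dv V}e^{-\phi}$.

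\begin{lemma}\label{basic}
There is $C_0$, depending only on $\Omega$, such that for all smooth compactly supported $V$,
$$
\int_Y\bigl(\phi_{j\bar k}V^j\overline{V^k}-C_0|V^t|^2\bigr)e^{-\phi}\le
\int_Y\bigl(|\dv V|^2+3|\bp V^\flat|^2_{\omega_1}\bigr)e^{-\phi}.
$$
\end{lemma}

\begin{proof}
We start from Siu's $\p\bp$-Bochner identity \cite{Si82}, which involves no metric on $Y$. Put $a_{jk}:=\p_{\bar k}V^j$. The expression $\p_j\p_{\bar k}(V^j\overline{V^k}e^{-\phi})$ is a global exact top-degree form. Expanding it and integrating by parts once gives
$$
\int_Y|\dv V|^2e^{-\phi}=\int_Y\Bigl(\phi_{j\bar k}V^j\overline{V^k}+\sum_{j,k}a_{jk}\overline{a_{kj}}\Bigr)e^{-\phi}.
$$
In a frame which is unitary for $\omega_1$ at a given point,
$$
\sum_{j,k}a_{jk}\overline{a_{kj}}=|a|^2-\sum_{j<k}|a_{jk}-a_{kj}|^2=|\bp V|^2-|\bp V\lc\omega_1|^2 .
$$
Up to constants of modulus one, $\bp V^\flat$ is the sum of $\bp V\lc\omega_1$, of $\bp V\lc\eta$, and of $V\lc\bp\Omega_1=V^t\sigma$. Since $\eta$ is small and $\omega_1\ge\omega/2$, we may assume $|\bp V\lc\eta|\le\frac12|\bp V|$. Hence
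$$
|\bp V\lc\omega_1|^2\le3|\bp V^\flat|^2+C_0|V^t|^2+\tfrac34|\bp V|^2,
$$
and the lemma follows.
\end{proof}

\subsection{An approximate $\bp$-equation}
The next statement is modelled on the twisted estimates with an error term in \cite{Ca17,ZZ18}, which go back to Demailly. Its norms are taken with respect to $\omega$ and $e^{-\phi}$ on $\X_r$.

\begin{proposition}\label{dbar}
Let $\phi$ be a weight near $\overline{\X_r}$ which is smooth outside a proper analytic set $Z$, tends to $-\infty$ at $Z$, and satisfies $\ddb\phi\ge-\ep\omega$. Let $0<a<r$. Let $f=f_1\,d\bar t+f_2$ be a $\bp$-closed $F$-valued $(0,1)$-form, with $f_1,f_2\in L^2$ and $f_1$ supported in $\{|t|\le a\}$. Then $f=\bp v+w$ on $\X_r$, with $v,w\in L^2$ and
$$
\|tv\|^2\le Ca^2\|f_1\|^2,\qquad \|w\|^2\le C\bigl(\ep|\log a|\,a^2\|f_1\|^2+\|f_2\|^2\bigr).
$$
\end{proposition}

\begin{proof}
Let $Y:=\X_r\setminus Z$. Write $\phi$ as a smooth weight plus a function $\gamma\le-1$, and let $\omega_P$ be the Poincar\'e metric of $\{|t|<r\}$. For small $\kappa>0$ take
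$$
\widehat\omega:=\kappa\bigl(\pi^*\omega_P-\ddb\log(-\gamma)\bigr).
$$
Then $\omega_1\ge\omega/2$, and $\omega_1$ is complete on $Y$. Until the last paragraph, norms refer to $\omega_1$. We replace $\phi$ by $\phi+C_0|t|^2$, which changes the norms by bounded factors and gives $\ddb\phi\ge-\ep\omega+C_0\,i\,dt\wedge d\bar t$.

Put
$$
\psi:=-\log(|t|^2+a^2)\ge2,\qquad \rho:=\psi+\log\psi,\qquad b:=\frac{a^2}{(|t|^2+a^2)^2}.
$$
Then $-\rho_{t\bar t}\ge b+|\psi_t|^2/\psi^2$ and $|\rho_t|\le\frac32|\psi_t|$. Also $\rho\le\psi^2$ and $\rho\le4|\log a|$. Lemma \ref{basic} for the weight $\phi-\log\rho$ gives
$$
\int\bigl(-\rho_{t\bar t}|V^t|^2-\ep\rho|V|_\omega^2\bigr)e^{-\phi}\le
\int\bigl(\rho|\dv V|^2+2|\rho_t||V^t||\dv V|+3\rho|\bp V^\flat|^2\bigr)e^{-\phi}.
$$
The middle term on the right is at most $|\psi_t|^2|V^t|^2/\psi^2+\frac94\psi^2|\dv V|^2$. Therefore
\begin{equation}\label{twisted}
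\int b|V^t|^2e^{-\phi}\le4\|\psi\dv V\|^2+8\ep|\log a|\,\|V\|^2+12|\log a|\,\|\bp V^\flat\|^2 .
\end{equation}
By completeness and Friedrichs' lemma, \eqref{twisted} holds whenever $V$, $\dv V$ and $\bp V^\flat$ are in $L^2$.

Let $\mathcal H$ be the closed space of $L^2$ vector fields $W$ with $\bp W^\flat=0$. As $\eta$ is small, we may assume that $\langle W^\flat,V\rangle$ differs from the inner product $(W,V)$ by at most $\frac12\|W\|\|V\|$. In particular, $\flat$ maps $\mathcal H$ onto the space of $\bp$-closed $L^2$ forms.

Let $V$ be smooth with compact support. By the Lax--Milgram lemma there is $V_1\in\mathcal H$ with $\|V_1\|\le3\|V\|$ and $\langle W^\flat,V-V_1\rangle=0$ for all $W\in\mathcal H$. So $V-V_1$ annihilates every $\bp$-closed $L^2$ form. This implies $\langle f,V\rangle=\langle f,V_1\rangle$ and $\dv V_1=\dv V$. Since $1/b\le4a^2$ on the support of $f_1$, inequality \eqref{twisted} for $V_1$ yields
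$$
|\langle f,V\rangle|\le Ca\|f_1\|\,\|\psi\dv V\|+C\bigl(\sqrt{\ep|\log a|}\;a\|f_1\|+\|f_2\|\bigr)\|V\|.
$$
The Hahn--Banach theorem now gives $f=\bp v+w$ on $Y$, with $\|v/\psi\|\le Ca\|f_1\|$ and the required bound on $w$.

Finally, let $\kappa\to0$ and take weak limits; the estimates then hold for $\omega$. The function $\psi$ is bounded and $|t|\psi\le1$. The equation extends across $Z$, because $v$ and $f-w$ are locally square integrable \cite[Chapter VIII, Lemma 7.3]{De12}.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
We may assume $s\neq0$. Write $\phi=\phi_0+\gamma$, with $\phi_0$ smooth and $\gamma\le0$ near $\overline{\X_r}$. By the strong openness theorem \cite{GZ15}, there is a small $\tau>0$ such that $\Phi:=\phi+\tau\gamma$ satisfies
$$
\ddb\Phi\ge-\omega,\qquad I:=\int_{X_0}|s|^2e^{-\Phi}\le2\int_{X_0}|s|^2e^{-\phi}.
$$
This use of strong openness follows \cite{Ca17,ZZ18}. The proof has three steps.

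\begin{step}\textbf{Local extensions.}\end{step}
Since $r$ is small, $\X_r$ is covered by finitely many charts $U_i=B_i\times\{|t|<r\}$, where the $B_i$ are balls. Fix a partition of unity $\vartheta_i$ supported in smaller charts $B_i'\times\{|t|<r\}$, $B_i'\Subset B_i$. The bundle $L$ is trivial on each $U_i$.

Let $k$ be a large integer. Apply the classical theorem \cite{OT87} after the base change $t=\zeta^k$, and average the extension over the $k$-th roots of unity. This gives holomorphic extensions $s_i$ of $s\wedge dt$ to $U_i$ with
\begin{equation}\label{local}
\int_{U_i}|s_i|^2e^{-\Phi}|t|^{-2+2/k}\le CkI .
\end{equation}
Put $\tilde s:=\sum\vartheta_is_i$. On $\{|t|\ge2^{-2k}\}$ we have $|t|^{2/k}\ge1/16$. Hence, for one of the $k$ numbers $a=2^{-j}$ with $k\le j<2k$,
\begin{equation}\label{annulus}
a^{-2}\int_{a/2<|t|<a}|\tilde s|^2e^{-\phi}\le CI .
\end{equation}
Also $\int_{|t|<a}|\tilde s|^2e^{-\phi}\le Cka^{2-2/k}I\le CI$.

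The form $\bp\tilde s/t$ is smooth. It is a combination, with bounded coefficients, of the holomorphic sections $h=(s_i-s_j)/t$ on the overlaps of the smaller charts. There $|h|^2e^{-\phi_0}\le C_Lk$ near $X_0$, by \eqref{local} and Cauchy's inequalities. For $k\tau\ge2$, H\"older's inequality gives
$$
\int_{|t|<a}|h|^2e^{-\phi}\le\Bigl(\int|h|^2e^{-\Phi}|t|^{\frac2k}\Bigr)^{\frac1{1+\tau}}
\Bigl(\int_{|t|<a}|h|^2e^{-\phi_0}|t|^{-\frac2{k\tau}}\Bigr)^{\frac\tau{1+\tau}}\le C_Lk\,a^{\frac\tau{1+\tau}} .
$$
Since $a\le2^{-k}$, we conclude that
\begin{equation}\label{small}
\int_{|t|<a}|\bp\tilde s/t|_\omega^2e^{-\phi}\longrightarrow0\qquad\text{as }k\to\infty .
\end{equation}

\begin{step}\textbf{Approximate global extensions.}\end{step}
By Demailly's regularization theorem (\cite{De92}, \cite[Theorem 2.3]{DPS01}), which needs no K\"ahler metric, there are weights $\phi_l$ near $\overline{\X_r}$ decreasing to $\phi$ and satisfying the hypotheses of Proposition \ref{dbar} with $\ep=\ep_l\to0$. For each $k$ choose $l=l(k)\ge k$ with $\ep_l|\log a|\le1/k$.

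Fix a smooth function $\chi$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1,\infty)$, and evaluate it at $|t|^2/a^2$. The smooth form
$$
f:=\frac{\bp(\chi\tilde s)}t=a^{-2}\chi'\tilde s\,d\bar t+\chi\,\frac{\bp\tilde s}t
$$
is $\bp$-closed. Proposition \ref{dbar}, together with \eqref{annulus} and \eqref{small}, gives $f=\bp v_k+w_k$ with $w_k\to0$ in $L^2$. Moreover, $S_k:=\chi\tilde s-tv_k$ satisfies
$$
\bp S_k=tw_k,\qquad\int_{\X_r}|S_k|^2e^{-\phi_{l(k)}}\le CI .
$$

\begin{step}\textbf{Passage to the limit.}\end{step}
A subsequence of $S_k$ converges weakly to a holomorphic section $S$. By monotone convergence, $\int|S|^2e^{-\phi}\le CI$.

Let $s^0$ be a fixed holomorphic extension of $s\wedge dt$ to a ball centered on $X_0$. Then $(S_k-s^0)/t$ is in $L^2$, and its $\bp$ is $w_k$. Solving $\bp$ on the ball, we get $S_k-s^0=tH_k+o(1)$ in $L^2$, with $H_k$ holomorphic. So $S-s^0$ is a weak limit of holomorphic sections which vanish on $X_0$, and it vanishes on $X_0$ too. Theorem \ref{A} is proved. \qed

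\begin{remark}\label{sharp}
Nakamura \cite{Na75} found non-K\"ahler families in which $h^0(X_t,K_{X_t})$ jumps, so Theorem \ref{A} fails for a general $X_0$. For the twistor family of a K3 surface, $\pi_*K_{\X/\mathbb P^1}=\mathcal O(-2)$ is negatively curved. The optimal constant would force semipositive curvature, so it is not available in Theorem \ref{A}.
\end{remark}

\section{Deformation invariance of twisted plurigenera}

Let $M:=\frac1mL$, with smooth semipositive weight $\phi_M$. Fix a smooth weight $\phi_0$ on $K_\X+M$. Put $\theta:=\ddb\phi_0$, and let $\alpha$ be its class on the fibers. The expression $dV:=e^{\phi_0-\phi_M}$ is a smooth fiberwise volume form. We assume that $\alpha$ is nef on $X_0$. Constants may now depend on $m$ and $L$.

\subsection{Several useful results}
If $\beta\in H_t$ and $\alpha+[\beta]$ is a K\"ahler class, the Aubin--Yau theorem gives a unique smooth solution $u_\beta$ on $X_t$ of
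\begin{equation}\label{KE}
(\theta+\beta+\ddb u_\beta)^n=e^{u_\beta}dV,\qquad\theta+\beta+\ddb u_\beta>0 .
\end{equation}
It is smooth in $(t,\beta)$ by the implicit function theorem. By the maximum principle, it increases when $\beta$ increases pointwise.

Let $\omega_t\in H_t$ be the $(1,1)$-part of the harmonic representative of the constant class $[\omega_0]$. We shrink $r_0<1/2$ so that all $\omega_t$ are positive. Put $\Vol_\ep:=\int_{X_0}(\alpha+\ep[\omega_0])^n$.

\begin{lemma}\label{useful}
\begin{enumerate}
\item The class $\alpha$ is nef on $X_t$ for all $|t|\le r_0$ outside a countable set.
\item If $\alpha$ is nef on $X_t$, then $\int_{X_t}(\alpha+\ep[\omega_t])^n\le\Vol_\ep$.
\item There is $C$ such that $u_{\ep\omega_0}-\log\Vol_\ep\ge v-C$ on $X_0$, for all $0<\ep\le1$ and all $\theta$-plurisubharmonic $v\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Demailly--P\u aun \cite[Theorem 0.9]{DP04}, there is a countable set $\Sigma$ outside which the K\"ahler cones are invariant under parallel transport for the $(1,1)$-part of the Gauss--Manin connection. The class $\alpha$ is parallel. Given $\ep$, the class $\alpha+\ep[\omega_{t'}]$ is K\"ahler for $t'\notin\Sigma$ close to $0$. Transport it to $t\notin\Sigma$ along a path of bounded length avoiding $\Sigma$. We get a K\"ahler class $\alpha+O(\ep)$ on $X_t$.

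(2) On $X_t$, the class $[\omega_0]$ is represented by $\omega_t+\nu+\bar\nu$, with $\nu$ a holomorphic $2$-form. Let $\varpi$ be a K\"ahler form in $\alpha+\ep[\omega_t]$. Since $\nu^j\wedge\bar\nu^j\wedge\varpi^{n-2j}\ge0$,
$$
\Vol_\ep=\int_{X_t}(\varpi+\ep\nu+\ep\bar\nu)^n\ge\int_{X_t}\varpi^n .
$$

(3) Put $u:=u_{\ep\omega_0}$. We have $\int e^udV=\Vol_\ep$, so the submean inequality gives $|\sup u-\log\Vol_\ep|\le C$. Thus $(\theta+\ep\omega_0+\ddb u)^n\le C\Vol_\ep\,\omega_0^n$. The uniform estimate in nef classes (\cite[Theorem 4.1]{BEGZ10}, \cite{GPTW24}) says that, under this bound, $u-\sup u\ge v-C$ for every $(\theta+\ep\omega_0)$-plurisubharmonic $v\le0$, with $C$ independent of $\ep$.
\end{proof}

Choose a smooth splitting $H_t=\mathbb R\omega_t\oplus H_t'$. Choose a smooth Euclidean norm on $H'_t$ such that $\pm\beta'\le|\beta'|\omega_t$ pointwise for $\beta'\in H_t'$. Define
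$$
\mathcal C_t:=\{\beta=\lambda\omega_t+\beta':\lambda>0,\ |\beta'|\le\lambda/2\},\qquad
Q(\beta):=\lambda+\frac{4|\beta'|^2}\lambda .
$$
The function $Q$ is homogeneous of degree one, and
\begin{equation}\label{dominate}
\beta\le Q(\beta)\,\omega_t\qquad\text{if }|\beta'|\ge\lambda/4 .
\end{equation}

\subsection{Variation along a closed extension}
The following lemma adapts the computation of Schumacher \cite{Sc12} and P\u aun \cite{Pa17} to a twisting form which is not closed on $\X$.

\begin{lemma}\label{variation}
There are constants $D,C$ with the following property. Let $\beta=\lambda\omega_{t_0}+\beta'\in\mathcal C_{t_0}$, with $\alpha+[\beta]$ K\"ahler, and let $\Gamma$ be given by Lemma \ref{Gamma}. For $t$ near $t_0$ put
$$
\beta_t:=(1+D|t-t_0|^2)\,\Gamma^{1,1}|_{X_t}\in H_t,
$$
and let $u$ be the function on $\X$ equal to $u_{\beta_t}$ on $X_t$. Then $\theta+\ddb u\ge-C\lambda\omega$ at every point of $X_{t_0}$.
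\end{lemma}

\begin{proof}
Translate so that $t_0=0$. Consider the real $(1,1)$-forms
$$
\varpi^0:=\theta+\ddb u+\Gamma^{1,1},\qquad\varpi:=\varpi^0+D|t|^2\Gamma^{1,1}
$$
on $\X$, with coefficients $g^0$ and $g$. The indices $j,k,l$ are fiber indices. Let
$$
c:=g_{t\bar t}-g^{\bar kj}g_{t\bar k}g_{j\bar t},
$$
a smooth function on $X_0$. Then $\varpi\ge c\,i\,dt\wedge d\bar t$ along $X_0$. Since $|\Gamma|\le C\lambda$, it suffices to prove $c\ge-C\lambda$.

At a minimum point of $c$, choose coordinates $(z,t)$ in which
$$
g_{t\bar k}=0,\qquad g_{j\bar k}=\delta_{jk},\qquad\p_lg_{j\bar k}=0,\qquad\p_tg_{j\bar k}=0 .
$$
This is possible because $\varpi|_{X_0}$ is K\"ahler: the first and last conditions are achieved by a substitution $z\mapsto z+t(z_0+Az)$. At this point,
\begin{equation}\label{min}
0\le\sum_j\p_j\p_{\bar j}c\le\sum_j\p_j\p_{\bar j}g^0_{t\bar t},\qquad
\p_t\p_{\bar t}\log\det(g_{j\bar k})=\sum_j\p_t\p_{\bar t}g^0_{j\bar j}+D\tr_\varpi\beta .
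\end{equation}
As $\Gamma$ is closed, $\bp\varpi^0=-\p\Gamma^{0,2}$. In particular,
$$
\p_{\bar t}g^0_{j\bar j}-\p_{\bar j}g^0_{j\bar t}=-i\,\p_j\Gamma_{\bar t\bar j},\qquad
\p_{\bar t}g^0_{t\bar j}-\p_{\bar j}g^0_{t\bar t}=-i\,\p_t\Gamma_{\bar t\bar j}.
$$
Apply $\p_t$ to the first identity and $\p_{\bar j}$ to the conjugate of the second, and add. We obtain
$$
\sum_j\p_t\p_{\bar t}g^0_{j\bar j}=\sum_j\p_j\p_{\bar j}g^0_{t\bar t}+2\operatorname{Im}\sum_j\Upsilon_{j\bar j}.
$$
By Lemma \ref{Gamma}, $\Upsilon$ is a tensor. It can be estimated in a fixed atlas, where its size is at most $C\lambda$. Since $\beta\ge\lambda\omega_{t_0}/2$, the last term above is bounded in absolute value by $D\tr_\varpi\beta$ for a uniform $D$. With this choice of $D$, \eqref{min} gives $\p_t\p_{\bar t}\log\det(g_{j\bar k})\ge0$.

On the other hand, by \eqref{KE}, $\ddb\log\det(g_{j\bar k})=\varpi-\Gamma^{1,1}-\ddb\phi_M$ along $X_0$. Evaluating on the vector $\p_t$ of our coordinates, we get $c\ge\Gamma^{1,1}(\p_t,\p_{\bar t})$. The form $\Gamma^{1,1}$ has size $O(\lambda)$ and is at least $\lambda\omega_{t_0}/2$ on the fiber. So its value on any lift of $\p/\p t$ is at least $-C\lambda$.
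\end{proof}

\subsection{Proof of Theorem \ref{C}}
\setcounter{step}{0}

\begin{step}\textbf{The penalized family.}\end{step}
By homogeneity and Lemma \ref{Gamma} (3), the first two derivatives of $t\mapsto\log Q(\beta_t)$ at $t_0$ are bounded uniformly in $(t_0,\beta)$. Fix $B$ so large that
$$
y:=\log\frac{Q(\beta)}\ep-B|t|^2
$$
satisfies $y_{t\bar t}\le0$ at $t_0$ along every family $\beta_t$ of Lemma \ref{variation}. Along such a family,
\begin{equation}\label{penalty}
(y^2)_{t\bar t}=2|y_t|^2+2y\,y_{t\bar t}\le C_1\qquad\text{at }t_0,\text{ provided }y\ge0 .
\end{equation}
Here $C_1$ is independent of $\ep,t_0,\beta$.

By Lemma \ref{useful} (1), there is a subharmonic function $G=\sum_jc_j\log|t-t_j|\le0$ with $G(0)>-\infty$, such that $\alpha$ is nef on $X_t$ whenever $G(t)>-\infty$. For $x\in X_t$ and $\beta\in\mathcal C_t$ with $Q(\beta)\le1$, define
$$
W_\ep(x,\beta):=u_\beta(x)-\log\Vol_\ep-y^2+\ep G(t),
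$$
with the value $-\infty$ where $G(t)=-\infty$.

Suppose $G(t)>-\infty$. Since $\beta\le2\lambda\omega_t$, nefness and Lemma \ref{useful} (2) give
$$
\int_{X_t}e^{u_\beta}dV=\int_{X_t}(\alpha+[\beta])^n\le\max\{1,2\lambda/\ep\}^n\Vol_\ep .
$$
The functions $u_\beta$ are uniformly quasi-plurisubharmonic on the fibers. So the submean inequality yields $u_\beta-\log\Vol_\ep\le C+n|y|$, and
\begin{equation}\label{upper}
W_\ep\le C-\tfrac12y^2+\ep G(t).
\end{equation}
In particular, $W_\ep$ is upper semicontinuous. It attains its maximum when $x$ ranges over a compact set and $\beta$ over all the admissible forms.

\begin{step}\textbf{The limit function.}\end{step}
Define on $\X_{r_0}$
$$
U(x):=\sup\Bigl\{\limsup_{k\to\infty}W_{\ep_k}(x_k,\beta_k):\ \ep_k\to0,\ x_k\to x,\ \beta_k\text{ admissible}\Bigr\}.
$$
This function is upper semicontinuous and bounded above. Take $t=0$ and $\beta=\ep\omega_0$, so that $y=0$. Then Lemma \ref{useful} (3) gives
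\begin{equation}\label{minimal}
U|_{X_0}\ge v-C\qquad\text{for every $\theta$-plurisubharmonic $v\le0$ on }X_0 .
\end{equation}
Such functions $v$ exist because $\alpha$ is nef, so $U\not\equiv-\infty$.

\begin{step}\textbf{Positivity.}\end{step}
We claim that $\theta+\ddb U+C_1\,i\,dt\wedge d\bar t\ge0$. Let $h$ be smooth, and suppose that $U-h$ has a finite strict local maximum at $x$. By the viscosity characterization of plurisubharmonicity \cite{EGZ11}, it suffices to prove
\begin{equation}\label{test}
\theta+\ddb h+C_1\,i\,dt\wedge d\bar t\ge0\qquad\text{at }x .
\end{equation}

Choose $\ep_k\to0$ along which $U(x)$ is attained. Let $(x_k,\beta_k)$ maximize $W_{\ep_k}-h$, with $x_k$ in a small closed ball around $x$. The definition of $U$ and the strictness of the maximum imply $x_k\to x$ and $W_{\ep_k}(x_k,\beta_k)\to U(x)$. By \eqref{upper}, the values $y_k$ of $y$ are bounded. Hence $Q(\beta_k)=O(\ep_k)$.

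We have $y_k\ge0$, since otherwise a slight dilation of $\beta_k$ would increase $W_{\ep_k}$. We may also assume that $\beta_k$ lies in the interior of the cone. Indeed, if it does not, then by \eqref{dominate} we can replace it by $Q(\beta_k)\omega_t$. This does not change $y$ and does not decrease $u_\beta$.

Now apply Lemma \ref{variation} to $\beta_k$, with $t_0=\pi(x_k)$. The forms $\beta_t$ are admissible for $t$ near $t_0$. So $u-y^2-h+\ep_kG$ has a local maximum at $x_k$. The function $G\circ\pi$ is subharmonic on every holomorphic disk through $x_k$, and it is finite at $x_k$. It follows that $\ddb(u-y^2-h)\le0$ at $x_k$. By Lemma \ref{variation} and \eqref{penalty},
$$
\theta+\ddb h+C_1\,i\,dt\wedge d\bar t\ge-O(\ep_k)\,\omega\qquad\text{at }x_k .
$$
Letting $k\to\infty$ gives \eqref{test}.

Thus $\phi_1:=\phi_0+U+C_1|t|^2$ is a plurisubharmonic weight on $K_\X+M$. By \eqref{minimal}, it has minimal singularities on $X_0$. The weight $m\phi_1$ proves Theorem \ref{C}. \qed

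\subsection{Proof of Theorem \ref{B}}
For $m=1$, Theorem \ref{A} applies directly. Let $m\ge2$ and $0\neq s\in H^0(X_0,mK_{X_0}+L)$. The weight $\phi:=(m-1)\phi_1+\phi_M$ on $(m-1)K_\X+L$ is plurisubharmonic. By \eqref{minimal}, $|s|^2\le Ce^{m\phi_1}$ on $X_0$, and so
$$
|s|^2e^{-\phi}\le Ce^{\phi_1-\phi_M}=Ce^UdV .
$$
This is integrable on $X_0$, and Theorem \ref{A} extends $s$.

In both cases, the extensions of a basis remain linearly independent on the nearby fibers. Together with upper semicontinuity, this shows that $h^0(X_t,mK_{X_t}+L)$ is constant for small $t$. \qed

\begin{remark}\label{notnef}
Nefness is used to have smooth solutions of \eqref{KE} for arbitrarily small $\beta$. Without it the solutions have poles, and the maximum principle in Lemma \ref{variation} does not apply as it stands. By Theorem \ref{A}, the general twisted problem would follow from Theorem \ref{C} with ``pseudo-effective'' in place of ``nef''. We have not proved this.
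\end{remark}

\section{Deformation invariance of twisted Hodge numbers}

Here we prove Theorem \ref{D}. The statement is local on $\Delta$, so we work near $t=0$ with a smooth family of K\"ahler metrics on the fibers. Let $D=D'+\bp$ be the Chern connection of $E$, with curvature $\Theta$. Let $\square_t$ be the Dolbeault Laplacian on $E$-valued $(n,q)$-forms on $X_t$.

\setcounter{step}{0}
\begin{step}\textbf{The variation of $\bp$.}\end{step}
Fix a smooth $(1,0)$-lift $v$ of $e^{i\vartheta}\p/\p t$, where $\vartheta$ is a real constant, and fix $t_0$. Use the flow of $v+\bar v$, and parallel transport in $E$, to identify $X_{t_0+\tau e^{i\vartheta}}$ and its bundle with $X_{t_0}$ and its bundle, for small real $\tau$. The complex structure is then given by a Beltrami differential $\varphi=\tau\varphi_1+O(\tau^2)$, with $\bp\varphi_1=0$. The connection is $D+\tau\,(v+\bar v)\lc\Theta+O(\tau^2)$.

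The operator $e^{\iota_\varphi}$ maps the $(n,q)$-forms of $X_{t_0}$ isomorphically onto those of the new fiber. On the latter, $\bp$ equals the full covariant derivative. After conjugation by $e^{\iota_\varphi}$, it therefore becomes $\bp+\tau R+O(\tau^2)$, where
$$
Rs=D'(\varphi_1\lc s)+(v\lc\Theta)\wedge s .
$$

For an $(n,q+1)$-form $\xi$, the Bochner--Kodaira--Nakano identity on $X_{t_0}$ reads
$$
(\square\xi,\xi)=\|D'^*\xi\|^2+([i\Theta,\Lambda]\xi,\xi),
$$
and both terms on the right are nonnegative. In a unitary frame, apply the Cauchy--Schwarz inequality for the Nakano form of $E$ \emph{on $\X$} to the tensors $v\otimes s_K$ and $\sum_k\p_k\otimes\xi_{kK}$, and sum over the multi-indices $K$ of length $q$. This bounds $|((v\lc\Theta)\wedge s,\xi)|$ by $C\|s\|\,([i\Theta,\Lambda]\xi,\xi)^{1/2}$. Hence
\begin{equation}\label{R}
|(Rs,\xi)|\le C\|s\|\,(\square\xi,\xi)^{1/2},
\end{equation}
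with $C$ uniform in $t_0$ and $\vartheta$.

\begin{step}\textbf{The small eigenvalues.}\end{step}
Choose $\delta>0$ below the first positive eigenvalue of $\square_0$. For small $t$, exactly $h^q(X_0,K_{X_0}\otimes E)$ eigenvalues of $\square_t$ lie in $[0,\delta)$. Their sum $\Xi(t)\ge0$ is a smooth function of $t$. Its $\tau$-derivative at $t_0$ is $\sum(\dot\square e,e)$, where $e$ runs over an orthonormal basis of the corresponding eigenforms.

Let $J$ be the endomorphism of order zero which gives the $\tau$-derivative of the inner product. The $\tau$-derivative of $\bp^*$ is $R^*+[\bp^*,J]$. Therefore
\begin{align*}
(\dot\square e,e)={}&2\operatorname{Re}(Re,\bp e)+2\operatorname{Re}(R\bp^*e,e)\\
&+(J\bp e,\bp e)-(J\bp^*e,\bp^*e)+(Je,\bp\bp^*e)-(J\bp^*\bp e,e).
\end{align*}
Let $\square e=\ell e$. The numbers $\|\bp e\|^2$, $\|\bp^*e\|^2$, $\|\bp\bp^*e\|$ and $\|\bp^*\bp e\|$ are at most $\ell$, and $(\square\bp e,\bp e)\le\ell^2$. By \eqref{R}, each of the six terms is $O(\ell)$.

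Thus $|d\Xi|\le C\,\Xi$. Since $\Xi(0)=0$, Gronwall's lemma gives $\Xi\equiv0$. All the small eigenvalues vanish, and Theorem \ref{D} follows. \qed

\end{document}
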